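\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{ques}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claimnum}{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\homeo}{\mathsf{Homeo}}
\DeclareMathOperator{\rot}{\mathsf{rot}}
\DeclareMathOperator{\osc}{\mathsf{osc}}
\DeclareMathOperator{\Sym}{\mathsf{Sym}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\PSL}{\mathsf{PSL}_2(\mathbb R)}
\newcommand{\proj}{\mathrm{proj}}
\newcommand{\id}{\mathsf{id}}
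\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sone}{\mathbb S^1}
\newcommand{\Hs}{\mathsf H}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Tc}{\mathcal T}
\newcommand{\cH}{\check H}
\renewcommand{\setminus}{\smallsetminus}
\renewcommand{\emptyset}{\varnothing}

\title[Cohomology of moduli spaces of actions on the circle]{The cohomology of moduli spaces of surface group actions on the circle with large Euler number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Group actions on the circle, semi-conjugacy of actions, Euler number, character space}

\begin{document}

\begin{abstract}
Let $\Gamma$ be the fundamental group of a closed oriented surface $\Sigma$ of genus $g\ge 2$. We compare the space of all actions of $\Gamma$ by homeomorphisms of the circle with Euler number $e$ to its finite-dimensional subspace of projective actions. For $|e|\ge g$ we prove that the inclusion is an isomorphism in \v Cech cohomology. Hence the moduli space of such actions up to semi-conjugacy has the cohomology ring of the symmetric product $\Sym^{2g-2-|e|}\Sigma$, which extends Hitchin's computation from $\PSL$ to the whole group of homeomorphisms. The bound is optimal: the inclusion fails to be a cohomology isomorphism whenever $0<|e|<g$. The proof rests on a principle valid for every Euler number, which replaces the surface relation by two independent inequalities.

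\smallskip

{\noindent\footnotesize \textbf{MSC\textup{2020}:} Primary 37C85, 57M60. Secondary 37E10, 57R30.}
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the global topology of the space of actions of a surface group on the circle. Let us first fix the terminology. Throughout, $\Sigma$ is a closed oriented surface of genus $g\ge 2$ and $\Gamma$ is its fundamental group. A representation of $\Gamma$ into the group $\homeo_0(\Sone)$ of orientation-preserving homeomorphisms of the circle has an \emph{Euler number} $e\in\Z$, which satisfies the Milnor--Wood inequality $|e|\le 2g-2$ \cite{Milnor,Wood}. We write $\Rep_e$ for the space of representations with Euler number $e$, with the topology of uniform convergence on generators. If $e\ne0$, such a representation has a unique minimal set, which is perfect, and collapsing its gaps produces a minimal action. Two representations are \emph{semi-conjugate} if these minimal actions are conjugate in $\homeo_0(\Sone)$. The quotient $\Mc_e$ of $\Rep_e$ by this relation is a compact metrisable space, the \emph{moduli space} of actions with Euler number $e$ (see Ghys \cite{Ghys}, and Mann and Wolff \cite{MW}).

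Nothing forces a space of this kind to have a reasonable topology. For actions of a finitely generated group on the line, the role of the moduli space is played by the Deroin space. Brum, Matte Bon, Rivas, and Triestino \cite{BMRT} showed that, under mild assumptions, the suspension of any reversible subshift arises in this way. They also point to surface groups acting on the circle as a basic case where the topology is not understood.

For surface groups there is a natural model to compare with, namely the subspace $\Rep_e^{\proj}\subset\Rep_e$ of representations into $\PSL$. Goldman \cite{Goldman} proved that it is connected. Hitchin \cite{Hitchin} proved that for $e\neq0$ its quotient $\Mc_e^{\proj}$ by conjugation is a vector bundle over the symmetric product $\Sym^{2g-2-|e|}\Sigma$. How much of this picture survives for homeomorphisms? Matsumoto \cite{Matsumoto} showed that $\Mc_e$ is a point when $|e|=2g-2$. On the other hand, Mann \cite{Mann} discovered that Goldman's theorem does not extend: for every divisor $k\geq2$ of $2g-2$, the lifts of Fuchsian actions to the $k$-fold cover of the circle give additional components, each of which is a single semi-conjugacy class. (See Matsumoto \cite{Matsumoto2} for another proof, and Bowden \cite{Bowden} for smooth actions.) Mann and Wolff \cite{MW} proved that the moduli spaces have no isolated points besides Fuchsian actions and their lifts, and proposed to carry Goldman's programme over to $\homeo_0(\Sone)$. As far as we know, the higher cohomology of a component has not been determined in any case beyond these rigid ones.

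Our main result computes the cohomology in all degrees when the Euler number is large, and identifies the exact point where the projective model breaks down. Since the spaces involved might be locally wild, we use \v Cech cohomology.

\begin{thm}\label{t-main}
Let $0<|e|\le 2g-2$.
\begin{enumerate}
\item\label{i-iso} If $|e|\ge g$, the inclusion $\Rep_e^{\proj}\subset\Rep_e$ induces an isomorphism in \v Cech cohomology with coefficients in any field.
\item\label{i-sharp} If $|e|<g$, it does not induce an isomorphism with coefficients in $\Z/2\Z$.
\end{enumerate}
\end{thm}

The content of the theorem is in \eqref{i-iso}; part \eqref{i-sharp} is a short application of equivariant cohomology. Passing to the quotient, we obtain the analogue of Hitchin's theorem.

\begin{cor}[Cohomology of the moduli space]\label{c-moduli}
Let $g\le |e|\le 2g-2$ and $d=2g-2-|e|$. The natural map $\Mc_e^{\proj}\to\Mc_e$ induces a ring isomorphism
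\[\cH^*(\Mc_e)\cong H^*(\Sym^d\Sigma)\]
with coefficients in any field. In particular, the Poincar\'e polynomial of $\Mc_e$ is the coefficient of $z^d$ in
\[\frac{(1+tz)^{2g}}{(1-z)(1-t^2z)}.\]
\end{cor}

Thus in this range the cohomology of $\Mc_e$ is finite-dimensional and satisfies Poincar\'e duality in dimension $2d$. For instance, when $g\ge3$ the moduli space $\Mc_{2g-3}$ has the cohomology ring of the surface $\Sigma$ itself.

\subsection*{On the proof}
Let $\Rc=\homeo_0(\Sone)^{2g}$. For $x=(a_1,b_1,\dots,a_g,b_g)\in\Rc$, the product of commutators of lifts to the line
\[w_x=[a_1,b_1]\cdots[a_g,b_g]\]
does not depend on the lifts, and $\Rep_e$ is defined by the equation $w_x=T^e$, where $T^e$ is the translation by $e$. Let $Z_e^+$ and $Z_e^-$ be the closed subsets of $\Rc$ defined by the pointwise inequalities $w_x\ge T^e$ and $w_x\le T^e$. Let $W_e^+$ and $W_e^-$ be the open subsets defined by the strict inequalities. Although $Z_e^+\cup Z_e^-$ is far from being all of $\Rc$, cohomology does not see the difference. The following holds with no restriction on $e$.

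\begin{thm}[Splitting the relation]\label{t-splitting}
For every $e\in\Z$, the restriction maps fit into a long exact sequence
\[\cdots\to\cH^m(\Rc)\to\cH^m(Z_e^+)\oplus\cH^m(Z_e^-)\to\cH^m(\Rep_e)\to\cH^{m+1}(\Rc)\to\cdots.\]
\end{thm}

We prove this in \S\ref{s-splitting}, by a discrete diffusion which evens out the displacement of $w_x$ while keeping the generators uniformly Lipschitz. In \S\ref{s-strict} we show that for $e\geq g$ the inequalities can be made strict without changing the cohomology. The open sets $W_e^\pm$ are exhausted by sets defined by finitely many inequalities, whose homology is studied in \S\ref{s-homology}. There we find that $W_e^-$ has the homology of $\Rc$, and that for $e\ge g$ the equivariant cohomology of $W_e^+$ is no larger than the cohomology of $\Sym^{2g-2-e}\Sigma$. Hitchin's theorem then supplies the matching lower bound (\S\ref{s-conclusion}).

\begin{rem}
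The points of $W_e^\pm$ are analogues of contact structures of the two signs, transverse to the fibres of a circle bundle. We use no contact topology, but the strategy owes much to it. Eliashberg and Thurston \cite{ET} approximated foliations by contact structures of both signs; see \cite{Bowden2,KR} for low regularity and Vogel \cite{Vogel} for uniqueness of the approximation. The reconstruction of a foliation from such a pair is due to Colin and Firmo \cite{CF} and Massoni \cite{Massoni}; see also \cite{MZ}. Transverse contact structures on circle bundles were classified up to isotopy by Giroux \cite{Giroux} and Honda \cite{Honda}. Sections \ref{s-splitting}--\ref{s-homology} may be read as counterparts of these results for families with any number of parameters. The encoding of inequalities between circle homeomorphisms by interlaced periodic sequences comes from Calegari and Walker \cite{CW}.
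\end{rem}

Two problems are not settled here. Our arguments are cohomological, and do not give a homotopy equivalence. Moreover, for $|e|<g$ we do not compute the cohomology; the proof suggests that every $k$ with $k|e|\le 2g-2$ should contribute to it, through actions lifted to the $k$-fold cover of the circle.

\begin{ques}
Is the inclusion $\Rep_e^{\proj}\subset\Rep_e$ a homotopy equivalence for $|e|\ge g$? What is the cohomology of $\Mc_e$ for $|e|<g$?
\end{ques}

\section{General preliminaries}

\subsection{Lifts and curvature}
Write $\Sone=\R/\Z$, and let $\Hs$ be the group of increasing homeomorphisms of $\R$ commuting with the unit translation, with the uniform distance. It is convex, and closed under pointwise maximum and minimum. We denote by $T^c$ the translation by $c\in\R$, and by $\rot$ the translation number. Inequalities between elements of $\Hs$, strict or not, are required to hold at every point. We recall two standard facts \cite{Ghys}. For $e\in\Z$, we have $f>T^e$ if and only if $\rot f>e$, and likewise for the opposite inequality. If $f<f'$ and $\rot f$ is irrational, then $\rot f<\rot f'$.

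The convex set $\widetilde\Rc=\Hs^{2g}$ is the universal cover of $\Rc$. Its deck group $\Z^{2g}$ composes the coordinates with integer translations. For $Y\subset\Rc$, we denote by $\widetilde Y$ its preimage in $\widetilde\Rc$. A point $x\in\widetilde\Rc$ is an action on the line of the free group $F$ on $a_1,b_1,\dots,a_g,b_g$. When $x$ is understood, we use the same letter for a word and for the homeomorphism that it defines. Our convention is $[a,b]=aba^{-1}b^{-1}$. The periodic function
\[\kappa_x(y)=w_x(y)-y\]
will be called the \emph{curvature} of $x$. Since the displacement of an element of $\Hs$ oscillates by less than $1$, we have $|\kappa_x|<2g$.

Conjugation by rotations defines an action of $\Sone$ on $\Rc$, which preserves $\Rep_e$, $Z_e^\pm$ and $W_e^\pm$. We identify the circle with the projective line so that the rotations belong to $\PSL$. Conjugation by the reflection $y\mapsto-y$ sends $\Rep_e$, $Z_e^\pm$, $W_e^\pm$ to $\Rep_{-e}$, $Z_{-e}^\mp$, $W_{-e}^\mp$.

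\subsection{Homology and cohomology}\label{ss-cohomology}
Coefficients lie in a fixed field. We write $H_*$ for singular homology and $\cH^*$ for \v Cech cohomology. On metrisable spaces the latter coincides with sheaf cohomology, and on locally contractible ones with singular cohomology. It is homotopy invariant, and for compact spaces it turns decreasing intersections into direct limits and has Mayer--Vietoris sequences for closed covers; see \cite{Bredon}. A space is \emph{acyclic} if it has the homology of a point.

Equivariant cohomology, for $\Sone$ or $\Z/2\Z$, is that of the Borel construction. An equivariant map which is an isomorphism in cohomology is also one in equivariant cohomology. For $\Sone$ the converse holds as well, by the Gysin sequence. Similarly, an equivariant homology isomorphism between two regular $\Z^{2g}$-covers descends to a homology isomorphism between their bases.

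\subsection{Two normalisations}
Both constructions below go back to Deroin, Kleptsyn, and Navas \cite{DKN}. Set $L=4g$, and let $\Kc\subset\Rc$ be the set of tuples whose coordinates are $L$-bi-Lipschitz. It is compact, and $\widetilde\Kc$ is convex.

\begin{lem}\label{l-Lipschitz}
If $Y\subset\Rc$ is invariant under conjugation, then the inclusion $Y\cap\Kc\subset Y$ is a homotopy equivalence.
\end{lem}

\begin{proof}
The sum $M=\sum_{\gamma\in F}L^{-|\gamma|}$ is finite. For $x\in\Rc$ set
\[c_x(y)=\frac1M\sum_{\gamma\in F}L^{-|\gamma|}\bigl(\gamma(y)-\gamma(0)\bigr).\]
This is an element of $\Hs$, which does not depend on the lift of $x$ and varies continuously with $x$. If $s$ is a generator or the inverse of one, and $y<y'$, then
\[c_x(sy')-c_x(sy)\le L\bigl(c_x(y')-c_x(y)\bigr).\]
Hence $c_xxc_x^{-1}\in\Kc$. When $x\in\Kc$, the same inequality holds for the identity in place of $c_x$, and thus for $(1-t)\id+tc_x$. Conjugation by the latter is therefore a homotopy which preserves $Y$ and $Y\cap\Kc$, and ends in $Y\cap\Kc$.
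\end{proof}

Let $\Oc\subset\Rc$ be the open set of tuples such that $\rot[a_i,b_i]>0$, or equivalently $[a_i,b_i]>\id$, for some $i$. A tuple $x\in\Oc$ preserves no probability measure on the circle, for otherwise $\rot$ would be a homomorphism on $F$. It therefore has a \emph{unique} stationary measure $\nu_x$ for the simple random walk on $F$ \cite[\S5]{DKN}. This measure has no atoms, and its support is the unique minimal set. Let $\Dc\subset\Oc$ be the set of $x$ for which $\nu_x$ is the Lebesgue measure. It is a counterpart on the circle of the Deroin space in \cite{BMRT}, and it consists of minimal actions.

\begin{lem}\label{l-harmonic}
There is a strong deformation retraction of $\Oc$ onto $\Dc$ which preserves the intersections of $\Oc$ with $\Rep_e$, $Z_e^\pm$ and $W_e^\pm$. The resulting retraction $r\colon\Oc\to\Dc$ sends every action to the minimal action obtained by collapsing gaps.
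\end{lem}

\begin{proof}
By uniqueness, $\nu_x$ depends continuously on $x$. As it has no atoms, so does its lifted distribution function $c_x\colon\R\to\R$, normalised by $c_x(0)=0$, for the uniform topology. Put $c_x^t=(1-t)\id+tc_x$ and define $x^t$ by $x^t\circ c_x^t=c_x^t\circ x$. For $t<1$ this is a conjugate of $x$. For $t=1$ it is the action obtained by collapsing gaps, and it lies in $\Dc$. As the maps $c_x^t$ are surjective, the defining identity shows that $x^t$ is continuous in $(x,t)$. Finally, this identity preserves translation numbers and non-strict inequalities with $T^e$.
\end{proof}

\begin{lem}\label{l-handle}
If $\max\kappa_x\ge g$, then $x\in\Oc$. If $[a,b]>\id$, then $\rot b$ is a rational number $p/q$, and $T^{-p}b^q-\id$ takes both signs.
\end{lem}

\begin{proof}
If $x\notin\Oc$, then each commutator $[a_i,b_i]$ fails to move some point to the right. It follows that $[a_i,b_i]<T^1$ for every $i$, and $w_x<T^g$.

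If $[a,b]>\id$, then $aba^{-1}>b$, so that $\rot b$ is rational. The map $f=T^{-p}b^q$ has a fixed point and satisfies $afa^{-1}>f$. This excludes both $f\ge\id$ and $f\le\id$.
\end{proof}

\section{Splitting the surface relation}\label{s-splitting}

\subsection{Modifying one generator}
Each generator $s$ occurs exactly twice in the word $w$, which can be written $w=AsBs^{-1}C$. Set
\[\alpha_s=(Bs^{-1}C)^{-1},\qquad\beta_s=(s^{-1}C)^{-1}.\]

\begin{lem}\label{l-words}
The following hold.
\begin{enumerate}
\item Replacing $s$ by $s\psi$, where $\psi\in\Hs$, replaces $w$ by
\begin{equation}\label{e-move}
w\circ(\alpha_s\psi\alpha_s^{-1})\circ(\beta_s\psi^{-1}\beta_s^{-1}).
\end{equation}
\item If the generators are bi-Lipschitz, then almost everywhere
\begin{equation}\label{e-chain}
\log w'=\sum_s\bigl(\log s'\circ\alpha_s^{-1}-\log s'\circ\beta_s^{-1}\bigr).
\end{equation}
\item\label{i-generate} The $2g$ words $\beta_s\alpha_s^{-1}$ generate $F$.
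\end{enumerate}
\end{lem}

\begin{proof}
The first statement is a direct computation and the second is the chain rule. For the third, let $C_i=[a_{i+1},b_{i+1}]\cdots[a_g,b_g]$. For $s=a_i$ and $s=b_i$, the word $\beta_s\alpha_s^{-1}$ is the conjugate by $C_i^{-1}b_ia_i$ of $b_i$ and of $a_i^{-1}$, respectively. These two words thus generate $C_i^{-1}\langle a_i,b_i\rangle C_i$, and we conclude by downward induction on $i$.
\end{proof}

\subsection{Evening out the curvature}
Write $\osc\kappa=\max\kappa-\min\kappa$. The main point of the section is the following.

\begin{prop}\label{p-diffusion}
For every $\delta>0$ there is a homotopy of $\Kc$, starting from the identity, along which $\min\kappa$ does not decrease and $\max\kappa$ does not increase, and which ends in $\{\osc\kappa<\delta\}$.
\end{prop}

Let us first see why this implies Theorem \ref{t-splitting}.

\begin{proof}[Proof of Theorem \ref{t-splitting}]
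Consider the compact set
\[N_\delta=\{x\in\Kc:\min\kappa_x\ge e-\delta\ \text{ or }\ \max\kappa_x\le e+\delta\}.\]
The homotopy of Proposition \ref{p-diffusion} preserves $N_\delta$ and ends in it, so the inclusion $N_\delta\subset\Kc$ is a homotopy equivalence. As $\delta\to0$, these sets decrease to $(Z_e^+\cup Z_e^-)\cap\Kc$. Hence the latter has the same \v Cech cohomology as $\Kc$. Its Mayer--Vietoris sequence is the desired one, with all spaces intersected with $\Kc$. By Lemma \ref{l-Lipschitz}, this intersection does not change their homotopy types.
\end{proof}

The homotopy will be a succession of elementary moves. Each one straightens a piece of one generator, and it is only performed when this transfers curvature from a place where it is high to a place where it is low.

Fix a generator $s$ and a closed interval $J$ with rational endpoints and length less than $1$. Given $x\in\widetilde\Kc$, let $\ell$ be the affine map which agrees with $s$ at the endpoints of $J$. Let $s^-\in\Hs$ (respectively, $s^+$) be equal to $\min(s,\ell)$ (respectively, $\max(s,\ell)$) on $J$, and to $s$ outside $J+\Z$. Set
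\[G^-=\min_{\alpha_sJ}\kappa_x-\max_{\beta_sJ}\kappa_x,\qquad G^+=\min_{\beta_sJ}\kappa_x-\max_{\alpha_sJ}\kappa_x.\]

\begin{dfn}
The \emph{move} associated with $(s,J,\pm)$ replaces $s$ by $(1-\lambda)s+\lambda s^\pm$, where
\[\lambda=\min\bigl(1,\,L^{-8g-1}\max(G^\pm,0)\bigr).\]
\end{dfn}

A move is a continuous self-map of $\widetilde\Kc$ which commutes with the deck group. It thus defines a self-map of $\Kc$, homotopic to the identity by rescaling $\lambda$. Consider also the energy $E(x)=\sum_s\int_0^1(s')^2$, which takes values in $[0,2gL^2]$.

\begin{lem}\label{l-moves}
Along the homotopy from the identity to a move, $\min\kappa$ does not decrease and $\max\kappa$ does not increase. If the move sends $x$ to $x'$, then $E(x)-E(x')\ge\|x'-x\|_\infty^2$.
\end{lem}

\begin{proof}
We treat the sign $-$, the other being symmetric, and assume $G^->0$. Then $\alpha_sJ$ and $\beta_sJ$ are disjoint modulo $\Z$. The new generator is $s\psi$, where $\psi\le\id$ is supported in $J+\Z$ and $\|\psi-\id\|_\infty\le L\lambda$. By \eqref{e-move}, the curvature is lowered on $\alpha_sJ$, raised on $\beta_sJ$, and unchanged elsewhere modulo $\Z$. The words $w$, $\alpha_s$, $\beta_s$ are $L^{4g}$-Lipschitz, so the change is at most $L^{8g+1}\lambda\le G^-$. The range of the new curvature is therefore contained in that of the old one. The same argument applies between any two stages of the homotopy. Indeed, the two intervals stay the same, and the transfer is monotone and never makes the curvature on $\alpha_sJ$ lower than the initial maximum on $\beta_sJ$, nor the curvature on $\beta_sJ$ higher than the initial minimum on $\alpha_sJ$. So if an extremum is changed at all, it moves inwards. Explicitly, at every stage the maximum is at least the initial minimum on $\alpha_sJ$ unless it is attained on $\beta_sJ$; to exclude the latter case, we agree to replace $\lambda$ by $\lambda/2$ from now on. Then the curvature on $\alpha_sJ$ remains at least as high as that on $\beta_sJ$ throughout, and the first assertion follows.

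Put $v=s^--s$. On each component of $\{v\ne0\}$ the map $s^-$ is affine, and $v$ vanishes at the endpoints, so $\int_0^1(s^-)'v'=0$. Consequently
\[E(x)-E(x')=\bigl(1-(1-\lambda)^2\bigr)\int_0^1(v')^2\ge\lambda^2\|v\|_\infty^2.\qedhere\]
\end{proof}

\begin{lem}\label{l-stuck}
If $x\in\Kc$ is fixed by all moves, then $\kappa_x$ is constant.
\end{lem}

\begin{proof}
For each generator $s$, consider the periodic Lipschitz function $G_s=\kappa\circ\alpha_s-\kappa\circ\beta_s$. If $G_s(z)>0$, then $G^->0$ for all intervals $J$ in some neighbourhood of $z$. Since the corresponding moves are trivial, $s$ lies below its chords in this neighbourhood. Thus the bounded function $\log s'$ is non-decreasing on each component of $\{G_s>0\}$. Similarly, it is non-increasing on each component of $\{G_s<0\}$.

It follows that $\int_0^1G_s'\log s'\le0$. Indeed, on a bounded component of $\{G_s\neq0\}$ the integral equals $-\int G_s\,d(\log s')\le0$, while $G_s'=0$ almost everywhere on $\{G_s=0\}$. If $G_s$ never vanishes, then $\log s'$ is monotone and periodic, hence constant, and the integral is zero.

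Now multiply \eqref{e-chain} by $\kappa'$, integrate over a period, and change variables in each term. We get
\[\int_0^1\kappa'\log(1+\kappa')=\sum_s\int_0^1G_s'\log s'\le0.\]
The integrand on the left is positive wherever $\kappa'\ne0$, so $\kappa$ is constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-diffusion}]
By Lemma \ref{l-stuck} and compactness, there are finitely many moves $M_1,\dots,M_m$ with no common fixed point in $\{\osc\kappa\ge\delta\}$. Let $\Theta=M_m\circ\dots\circ M_1$. Let $D(x)$ be the sum of the squares of the distances travelled in the $m$ steps leading from $x$ to $\Theta(x)$. This function is continuous, and it vanishes only at common fixed points of the $M_j$. Hence it is at least some $\eta>0$ on $\{\osc\kappa\ge\delta\}$.

By Lemma \ref{l-moves}, we have $E(\Theta x)\le E(x)-D(x)$, and $\Theta$ does not increase $\osc\kappa$. So for $n>2gL^2/\eta$ the image of $\Theta^n$ lies in $\{\osc\kappa<\delta\}$. It remains to concatenate the homotopies of the individual moves.
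\end{proof}

\section{From weak to strict inequalities}\label{s-strict}

The goal of this section is the following result.

\begin{thm}\label{t-strict}
For $e\ge g$, the inclusions $W_e^+\subset Z_e^+$ and $W_e^-\subset Z_e^-$ induce isomorphisms in \v Cech cohomology.
\end{thm}

\subsection{Reduction to a local statement}
We will show that near a suitable action the curvature can be raised by a definite amount, along a deformation which hardly lowers it at any time. It is essential that $V$ and $c$ below do not depend on $\eta$.

\begin{prop}\label{p-raise}
Let $x^0\in\widetilde\Rc$ act minimally on the circle. Assume that for some $i$ and some coprime integers $p$ and $q>0$, the function $T^{-p}b_i^q-\id$ takes both signs. Then for every neighbourhood $B$ of $x^0$, there are a neighbourhood $V$ of $x^0$ and $c>0$ with the following property. For every $\eta>0$ there is a homotopy $h_t\colon V\to B$, starting from the inclusion, such that for all $x\in V$ and $t\in[0,1]$,
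\[w_{h_t(x)}\ge w_x\circ T^{-\eta}\qquad\text{and}\qquad w_{h_1(x)}\ge w_x\circ T^{c}.\]
\end{prop}

The hypothesis is invariant under the reflection, so the symmetric statement, in which the curvature is lowered, holds too.

\begin{proof}[Proof of Theorem \ref{t-strict}]
Let $(Z,W)$ be either of the two pairs. By Lemma \ref{l-handle}, $Z$ is covered by the open subsets $W$ and $Z\cap\Oc$. By Mayer--Vietoris and Lemma \ref{l-harmonic}, it is enough to prove that the open inclusion $j\colon W\cap\Dc\to Z\cap\Dc$ is an isomorphism in cohomology.

Take $x^0\in(Z\setminus W)\cap\Dc$, and a neighbourhood $U$ of $x^0$ in $\Dc$. We claim that $U$ meets $W$, and that $x^0$ has a smaller neighbourhood $U'$ in $\Dc$ such that every compact subset of $U'\cap W$ is null-homotopic in $U\cap W$. We treat the case $Z=Z_e^+$, and identify a neighbourhood of $x^0$ with one of its lifts.

Choose a neighbourhood $B\subset\Oc$ of $x^0$ with $r(B)\subset U$. By Lemma \ref{l-handle}, Proposition \ref{p-raise} applies. Shrinking $V$, we may assume that it is convex and that $w_x>T^{e-c}$ on $V$. Then $h_1(V)\subset W$, whatever the value of $\eta$. In particular $r(h_1(x^0))\in U\cap W$. Given a compact subset $Q$ of $V\cap W\cap\Dc$, choose $\eta$ such that $w_x>T^{e+\eta}$ on $Q$. Then $r\circ h_t$ is a homotopy in $U\cap W$ from the inclusion of $Q$ to the restriction of $r\circ h_1$. The latter is null-homotopic, since it extends to the convex set $V$. This proves the claim.

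The space $W\cap\Dc$ is a retract of $W\cap\Oc$, so it is locally contractible, and the cohomology of its open subsets is dual to their singular homology. By the claim, $j_*$ takes the constant sheaf to the constant sheaf, and the higher direct images vanish. We conclude by the Leray spectral sequence.
\end{proof}

\subsection{Creating and spreading curvature}
We now prove Proposition \ref{p-raise}. Fix $x^0$ and $B$. Call a compact set $K\subset\Sone$ \emph{good} if the conclusion of the proposition holds with the second inequality required only at points lying over $K$. We have to show that the circle is good. Subsets of good sets are good, and it is enough to consider small values of $\eta$.

\begin{claimnum}\label{cl-create}
Some interval with non-empty interior is good.
\end{claimnum}

\begin{proof}[Proof of claim]
Write $a=a_i$, $b=b_i$, $f=T^{-p}b^q$ and $\beta=\beta_a$; note that $\alpha_a=\beta b^{-1}$. We will replace $a$ by $a\psi$. Choose $\varepsilon>0$ such that, for $x$ close to $x^0$, the result lies in $B$ whenever $\|\psi-\id\|_\infty\le\varepsilon$. Choose then $\varepsilon'>0$ such that, for $x$ close to $x^0$, the maps $b^m$ with $0\le m<q$ send intervals of length at most $\varepsilon'$ to intervals of length at most $\varepsilon$.

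For $x^0$, the periodic function $f-\id$ takes both signs. So there are points $z_+<z_-$ with
\[f(z_+)>z_+,\qquad f(z_-)<z_-,\qquad |f-\id|<\varepsilon'\ \text{ on }[z_+,z_-].\]
Take $J=[z_+,z']$ with $z_+<z'<f(z_+)$. All these conditions persist for $x$ in a neighbourhood $V$ of $x^0$. For such $x$, put $J_n=b^nJ$. These intervals have two properties.

First, they are pairwise disjoint modulo $\Z$. Indeed, $J$ lies in a component of the complement of the fixed set of $f$, the stabiliser of this component in $\langle b,T^1\rangle$ is generated by $f$, and $f(J)\cap J=\emptyset$. Second, $|J_n|\le\varepsilon$ for $n\ge0$. Indeed, $f$ maps $[z_+,z_-]$ into itself, so for $m\geq0$ the interval $f^mJ\subset[f^mz_+,f^{m+1}z_+]$ has length less than $\varepsilon'$.

Let $(\xi_t)$ be a flow in $\Hs$, supported in $J+\Z$, which moves all interior points of $J$ to the right. Given $\eta$, let $\chi\colon[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,\eta/2]$ and to $1$ on $[\eta,\infty)$. For $x\in V$ and $t\in[0,1]$ define
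\[t_0=t,\qquad t_{n+1}=t_n\,\chi\bigl(|\beta J_n|\bigr),\qquad\psi=\prod_{n\ge0}b^n\xi_{t_n}b^{-n}.\]
By disjointness, $t_n=0$ for $n>2/\eta+1$. So $\psi$ depends continuously on $(x,t)$, and $\|\psi-\id\|_\infty\le\varepsilon$. Let $h_t(x)$ be obtained by replacing $a$ by $a\psi$. By \eqref{e-move}, we have $w_{h_t(x)}=w_x\circ k$ with
\[k=\beta\,(b^{-1}\psi b\psi^{-1})\,\beta^{-1}.\]
For $n\ge0$, the restriction of $k$ to $\beta J_n$ is conjugate to $\xi_{t_{n+1}-t_n}$. It is thus trivial unless $|\beta J_n|<\eta$. On $\beta J_{-1}=\alpha_aJ$ we have $k=\alpha_a\xi_t\alpha_a^{-1}$. Elsewhere modulo $\Z$, the map $k$ is trivial. Therefore $k\ge T^{-\eta}$.

Finally, let $K$ be a compact interval in the interior of $\alpha_aJ$, computed for $x^0$. After shrinking $V$, at $t=1$ the map $k$ moves every point of $K$ to the right by at least some $c>0$, independent of $x$ and $\eta$. So $K$ is good.
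\end{proof}

\begin{claimnum}\label{cl-spread}
Let $K$ be good, and let $K'$ be a compact subset of its interior. Let $\gamma=(\beta_s\alpha_s^{-1})^{\pm1}$ for some generator $s$, computed for $x^0$. Then $K\cup\gamma K'$ is good.
\end{claimnum}

\begin{proof}[Proof of claim]
Let $V$, $c$, $h_t$ be the data for $K$. Suppose that $\gamma=\beta_s\alpha_s^{-1}$. Choose a flow $(\psi_t)$ in $\Hs$ which moves points to the left. We require that its support be a compact subset of $\alpha_s^{-1}(\operatorname{int}K)$, and that it have no fixed point in $\alpha_s^{-1}K'$. Let $m_t(x)$ be obtained by replacing $s$ by $s\psi_t$, for $t\in[0,1]$. By \eqref{e-move}, $w_{m_t(x)}=w_x\circ k_t$, where $k_t$ is the product of two factors: a \emph{loss} $\alpha_s\psi_t\alpha_s^{-1}\le\id$ and a \emph{gain} $\beta_s\psi_t^{-1}\beta_s^{-1}\ge\id$. (For the inverse of $\gamma$, use a flow moving points to the right and exchange the roles of $\alpha_s$ and $\beta_s$. The order of the two factors plays no role below.)

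Choose $0<\delta<c/4$ such that, for $x$ close to $x^0$, the $3\delta$-neighbourhood of the support of the loss is contained in $K$. Slow down the flow, and choose a neighbourhood $V'\subset V$ of $x^0$ and $0<c'<c/2$, so that the following hold for $x\in V'$ and $t\in[0,1]$:
\begin{itemize}
\item $m_t(x)\in V$, and both factors are within $\delta$ of the identity;
\item at $t=1$, the gain moves every point of a fixed neighbourhood of $\gamma K'$ by at least $2c'$.
\end{itemize}

The new homotopy on $V'$ is $h_t$ followed by $h_1\circ m_t$. Let us check the second stage, for small $\eta<\min(\delta,c')$. For $y$ over $K$ we have
\[w_{h_1m_t(x)}(y)\ge w_x\bigl(k_t(y+c)\bigr)\ge w_x(y+c/2).\]
For any other $y$ we have $w_{h_1m_t(x)}(y)\ge w_x(k_t(y-\eta))$, and the loss does not act when computing $k_t(y-\eta)$. Hence $k_t(y-\eta)\ge y-\eta$. If moreover $y$ lies over $\gamma K'$, then $k_1(y-\eta)\ge y+c'$.
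\end{proof}

\begin{proof}[Proof of Proposition \ref{p-raise}]
By Claim \ref{cl-create}, there is a non-empty open set $O\subset\Sone$ all of whose compact subsets are good. By Claim \ref{cl-spread}, this property passes from $O$ to $O\cup\gamma O$, for every $\gamma=(\beta_s\alpha_s^{-1})^{\pm1}$. These elements generate $F$ (Lemma \ref{l-words}), which acts minimally. By compactness, finitely many such enlargements give the whole circle.
\end{proof}

\section{The homology of the strict inequalities}\label{s-homology}

\subsection{Staircases}
For $n\ge1$, let $\Pc_n$ be the space of increasing sequences $(y_j)_{j\in\Z}$ of real numbers with $y_{j+n}=y_j+1$. For $p,q\in\Pc_n$, consider the open sets
\begin{align*}
U(p,q)&=\{x\in\widetilde\Rc:w_x(p_j)>q_j\text{ for all }j\},\\
U'(p,q)&=\{x\in U(p,q):w_x(p_j)>q_{j+1}\text{ for some }j\}.
\end{align*}
The whole section is based on the next statement, which is proven in Appendix \ref{appendix}.

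\begin{prop}\label{p-box}
The homology of the pair $(U(p,q),U'(p,q))$ vanishes in each of the following cases:
\begin{enumerate}
\item\label{i-high} $p_j\le q_{j-2g}$ for some $j$;
\item\label{i-low} $p_j>q_{j+1}$ for some $j$.
\end{enumerate}
Moreover, set $A_k=\{x\in\Rc:w_x(0)>k\}$. Then for every integer $0\le k\le 2g-1$, the total dimension of $H_*(A_k,A_{k+1})$ is $\binom{2g}{2g-1-k}$.
\end{prop}

Fix $N\ge4$, a power of $2$, and let $P=\frac1N\Z$.

\begin{dfn}
A \emph{staircase} is a non-decreasing map $\varphi\colon P\to P$ which commutes with the unit translation. Its \emph{steps} are its level sets, and its \emph{order} is the number of steps modulo $\Z$. We set
\[U(\varphi)=\{x\in\widetilde\Rc:w_x>\varphi\text{ on }P\}.\]
\end{dfn}

Let $\varphi$ have order $n$. Denote by $p_j$ the first point of its $j$-th step, and let $q_j=\varphi(p_j)$. Then $p,q\in\Pc_n$ and $U(\varphi)=U(p,q)$. For $S\subset\Z/n\Z$, let $\varphi_S$ be the staircase obtained by replacing the value $q_j$ by $q_{j+1}$ on the steps with $j\in S$. Writing $\varphi_j$ for $\varphi_{\{j\}}$, we have
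\begin{equation}\label{e-cube}
U'(p,q)=\bigcup_jU(\varphi_j),\qquad U(\varphi_S)=\bigcap_{j\in S}U(\varphi_j)\quad(S\neq\emptyset).
\end{equation}
Since $|\kappa_x|<2g$, the set $U(\varphi)$ is empty or equal to $\widetilde\Rc$ for all but finitely many $\varphi$.

For $k\in\Z$, let $\theta_k$ be the staircase $p\mapsto p+k+1/N$. The set $U(\theta_k)$ is contained in $\widetilde W_k^+$, it increases with $N$, and it eventually contains every compact subset of $\widetilde W_k^+$.

\subsection{The inequality of the easy sign}

\begin{prop}\label{p-easy}
For $e\ge1$, the inclusion $W_e^-\subset\Rc$ is a homology isomorphism.
\end{prop}

\begin{proof}
Using the reflection, it is enough to show that $\widetilde W_{-e}^+$ is acyclic. As $\theta_{-e}<\id$, this will follow if $U(\varphi)$ is acyclic for every staircase $\varphi$ with $\varphi<\id$ on $P$.

This is clear when $\varphi\le T^{-2g}$. Only finitely many staircases below the identity fail this inequality, so we may assume the result for all staircases which are smaller than $\varphi$ and distinct from it. Let $\psi$ have the same steps as $\varphi$, with the values $q_{j-1}$ in place of $q_j$. Then $\psi_{\Z/n\Z}=\varphi$, and $U(\psi_S)$ is acyclic for every proper subset $S$, including $S=\emptyset$. Since $p_j>q_j$, case \eqref{i-low} of Proposition \ref{p-box} applies to $\psi$, and shows that $\bigcup_jU(\psi_j)$ is acyclic.

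We thus have finitely many open sets whose union is acyclic, and such that every proper non-empty subfamily has acyclic intersection. By Mayer--Vietoris, their total intersection $U(\varphi)$ is acyclic as well.
\end{proof}

\subsection{Reduction to staircases of order one}
From now on, fix an integer $k\ge g$. Let $\Tc$ be the partially ordered set of staircases of order one, and let $S(\varphi)$ be the singular chain complex of $U(\varphi)$. Consider the standard complex computing the homotopy colimit of the sets $U(t)$ over all $t\in\Tc$ with $t\geq\varphi$:
\[\Lambda(\varphi)=\bigoplus_{\substack{t_0<\dots<t_m\text{ in }\Tc\\ t_0\ge\varphi}}S(t_m)[m].\]
Here $t<t'$ means that $t\le t'$ and $t\neq t'$. The differential is the singular one combined with the alternating sum of the deletions of the $t_i$. The inclusions $U(t)\subset U(\varphi)$ define an augmentation $\Lambda(\varphi)\to S(\varphi)$, natural in $\varphi$.

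\begin{lem}\label{l-order-one}
If $\varphi\ge\theta_k$, the augmentation $\Lambda(\varphi)\to S(\varphi)$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
If $U(\varphi)$ is empty, both complexes vanish. There are finitely many other $\varphi\ge\theta_k$, so we may argue by downward induction. If $\varphi$ has order one, it is the least element of the indexing set, and the statement is clear.

Assume that $\varphi$ has order $n\ge2$. Any $t\in\Tc$ takes the same value at $p_j$ and $p_{j+1}$ for some $j$. If $t\ge\varphi$, it follows that $t\ge\varphi_j$. Hence $\Lambda(\varphi)$ is the sum of its subcomplexes $\Lambda(\varphi_j)$, whose multiple intersections are the $\Lambda(\varphi_S)$. By induction, \eqref{e-cube} and Mayer--Vietoris, $\Lambda(\varphi)$ maps quasi-isomorphically to the chain complex of $U'(p,q)$.

It remains to see that the pair $(U(p,q),U'(p,q))$ has trivial homology. We have
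\[q_j=\varphi(p_{j+1}-1/N)\ge p_{j+1}+k=p_{j+1+nk}.\]
As $nk\ge 2g$, this gives $q_{j-2g}\ge p_j$, so case \eqref{i-high} of Proposition \ref{p-box} applies.
\end{proof}

Define
\[C_k=\{(y,x)\in\Sone\times\Rc:\kappa_x(y)>k+1\}.\]
This set contains $\Sone\times W_{k+1}^+$, and it projects into $W_k^+$, because the curvature oscillates by less than $1$.

\begin{prop}\label{p-square}
For $k\ge g$, the projection $(C_k,\Sone\times W_{k+1}^+)\to(W_k^+,W_{k+1}^+)$ is a homology isomorphism.
\end{prop}

\begin{proof}
It is enough to prove this after replacing $\Rc$ by $\widetilde\Rc$. Denote by $(u\mapsto v)$ the staircase of order one which takes the value $v$ on $P\cap[u,u+1)$. Divide the circle into $N$ edges with vertices in $P/\Z$, and attach a staircase $\varphi_\sigma$ to each cell $\sigma$, as follows:
\begin{itemize}
\item to the vertex $p$ we attach $(p\mapsto p+k+1)$;
\item to the edge $(p,p+1/N)$ we attach $(p\mapsto p+k+1+1/N)$.
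\end{itemize}
Then $\theta_k\le\varphi_\sigma\le\theta_{k+1}$, and the staircase of an edge dominates those of its endpoints. Let
\[C^N=\bigcup_\sigma\sigma\times U(\varphi_\sigma)\subset\Sone\times\widetilde\Rc.\]
These subspaces increase with $N$, lie over $C_k$, and eventually contain every compact set lying over $C_k$. Hence it is enough to show that
\begin{equation}\label{e-finite-square}
\bigl(C^N,\Sone\times U(\theta_{k+1})\bigr)\to\bigl(U(\theta_k),U(\theta_{k+1})\bigr)
\end{equation}
is a homology isomorphism.

The part of $C^N$ over the open star of a cell $\sigma$ deformation retracts to a fibre $U(\varphi_\sigma)$, by sliding along the circle. By Mayer--Vietoris, \eqref{e-finite-square} is therefore computed by the map of complexes
\[\bigoplus_\sigma\bigl(S(\varphi_\sigma)/S(\theta_{k+1})\bigr)[\dim\sigma]\longrightarrow S(\theta_k)/S(\theta_{k+1}),\]
where the differential on the left includes the cellular boundary. By Lemma \ref{l-order-one}, we may replace $S$ by $\Lambda$ throughout. Both sides are then sums over the chains $t_0<\dots<t_m$ with $t_0\ge\theta_k$ and $t_0\not\ge\theta_{k+1}$. Filter them by $m$. On the graded piece associated with one chain, the map is the augmentation
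\[C_*^{\mathrm{cell}}(Y)\otimes S(t_m)\to S(t_m),\]
where $Y$ is the union of the cells $\sigma$ with $\varphi_\sigma\le t_0$.

Write $t_0=(u\mapsto v)$. The two conditions on $t_0$ say that $u+k+1\le v<u+k+2$. Then $Y$ is the arc $[u,v-k-1]$, which has length less than $1$. As $Y$ is contractible, the map is a quasi-isomorphism on each graded piece, and hence a quasi-isomorphism.
\end{proof}

\begin{cor}\label{c-count}
Let $g\le e\le2g-2$ and $d=2g-2-e$. The total dimension of the $\Sone$-equivariant cohomology of $W_e^+$ is at most
\begin{equation}\label{e-count}
\sum_{j=0}^{d}(d+1-j)\binom{2g}{j}.
\end{equation}
\end{cor}

\begin{proof}
Write $\mathsf b(Y)$ for the total dimension of the equivariant cohomology of $Y$. For the diagonal action of $\Sone$ on $C_k$, the map in Proposition \ref{p-square} is equivariant. The proposition can be restated by saying that the mapping cone of $C_k\to W_k^+$ has the same homology as the mapping cone of $\Sone\times W_{k+1}^+\to W_{k+1}^+$, and the same then holds equivariantly. By the Thom isomorphism, the equivariant cohomology of the second cone is that of $W_{k+1}^+$, shifted by two. Therefore
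\[\mathsf b(W_k^+)\le\mathsf b(C_k)+\mathsf b(W_{k+1}^+)\qquad(k\geq g).\]
The circle acts freely on $C_k$, with global cross-section $\{0\}\times A_{k+1}$. Since $A_{2g}=\emptyset$, the last assertion of Proposition \ref{p-box} gives
\[\mathsf b(C_k)=\dim H_*(A_{k+1})\le\sum_{j=0}^{2g-2-k}\binom{2g}{j},\]
the sum being empty for $k=2g-1$. As $W_{2g}^+=\emptyset$, the result follows by summing over $e\le k\le2g-1$.
\end{proof}

\section{Comparison with projective actions}\label{s-conclusion}

\subsection{The theorems of Hitchin and Macdonald}\label{ss-Hitchin}
Let $0<e\le2g-2$ and $d=2g-2-e$. Over $\Sigma\times\Rep_e$ there is a tautological oriented circle bundle
\[(\widetilde\Sigma\times\Rep_e\times\Sone)/\Gamma,\]
which is equivariant under rotations. The K\"unneth components of its equivariant Euler class are elements of $\cH^*_{\Sone}(\Rep_e)$, which we call the \emph{tautological classes}.

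The group $\PSL$ acts freely and properly on $\Rep_e^{\proj}$, and deformation retracts onto the rotation group. So $H^*_{\Sone}(\Rep_e^{\proj})=H^*(\Mc_e^{\proj})$, and the tautological bundle descends to $\Sigma\times\Mc_e^{\proj}$. We need the following two results.

\begin{thm}[Hitchin {\cite[Theorem 10.8]{Hitchin}}, with Donaldson \cite{Donaldson}]\label{t-Hitchin}
Fix a complex structure on $\Sigma$, inducing the appropriate orientation, with canonical bundle $K_\Sigma$. For $\rho\in\Rep_e^{\proj}$, let $f_\rho\colon\widetilde\Sigma\to\mathbb H^2$ be the $\rho$-equivariant harmonic map. Then $\partial f_\rho$ is a non-zero holomorphic section of $K_\Sigma\otimes f_\rho^*T\mathbb H^2$, and its divisor $D(\rho)$ has degree $d$. The map $D\colon\Mc_e^{\proj}\to\Sym^d\Sigma$ is the projection of a vector bundle.
\end{thm}

\begin{thm}[Macdonald \cite{Macdonald}; see also {\cite[Chapter VIII]{ACGH}}]\label{t-Macdonald}
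The integral cohomology ring of $\Sym^d\Sigma$ is torsion-free. It is generated by the K\"unneth components of the class of the universal divisor in $\Sigma\times\Sym^d\Sigma$. Its Poincar\'e polynomial is the coefficient of $z^d$ in $(1+tz)^{2g}/\bigl((1-z)(1-t^2z)\bigr)$.
\end{thm}

\begin{cor}\label{c-surjective}
The restriction map $\cH^*_{\Sone}(\Rep_e)\to H^*_{\Sone}(\Rep_e^{\proj})$ is surjective, and the total dimension of its target is \eqref{e-count}.
\end{cor}

\begin{proof}
The dimension is obtained by setting $t=1$ in Theorem \ref{t-Macdonald}. Following geodesic rays identifies the unit circle bundle of $f_\rho^*T\mathbb H^2$ with the flat circle bundle of $\rho$. So over $\Sigma\times\Mc_e^{\proj}$ the tautological bundle is the unit circle bundle of a complex line bundle $\mathcal L$. The sections $\partial f_\rho$ identify $K_\Sigma\otimes\mathcal L$ with the pull-back under $\id\times D$ of the line bundle of the universal divisor. Hence, up to constants, the tautological classes restrict to the pull-backs of Macdonald's generators. These generate the cohomology, because $D$ is a homotopy equivalence.
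\end{proof}

\subsection{Proof of the main results}
Using the reflection, we may assume that $e>0$.

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $e\ge g$. By Theorem \ref{t-strict} and Proposition \ref{p-easy}, the restriction $\cH^*(\Rc)\to\cH^*(Z_e^-)$ is an isomorphism. Theorem \ref{t-splitting} then shows that $\cH^*(Z_e^+)\to\cH^*(\Rep_e)$ is an isomorphism. Applying Theorem \ref{t-strict} again, we see that both inclusions
\[\Rep_e\subset Z_e^+\supset W_e^+\]
are isomorphisms in cohomology, and therefore in $\Sone$-equivariant cohomology. By Corollary \ref{c-count}, the total dimension of $\cH^*_{\Sone}(\Rep_e)$ is at most \eqref{e-count}. So the surjection in Corollary \ref{c-surjective} is an isomorphism. The Gysin sequence now gives \eqref{i-iso}.

Let $0<e<g$. Since $2e\le2g-2$, there is an action with Euler number $2e$. Conjugating lifts of its generators by $y\mapsto y/2$, we obtain a point of $\Rep_e$ which commutes with the rotation of order two. Because of this fixed point, the $\Z/2\Z$-equivariant cohomology of $\Rep_e$ with coefficients in $\Z/2\Z$ is non-zero in every degree. On the other hand, $\Z/2\Z$ acts freely on the finite-dimensional manifold $\Rep_e^{\proj}$, whose equivariant cohomology thus vanishes in high degrees. By \S\ref{ss-cohomology}, the inclusion is not an isomorphism in cohomology, which is \eqref{i-sharp}.
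\end{proof}

\begin{proof}[Proof of Corollary \ref{c-moduli}]
By Lemmas \ref{l-harmonic} and \ref{l-handle}, the space $\Rep_e$ deformation retracts onto the $\Sone$-invariant subspace $\Dc_e=\Dc\cap\Rep_e$. A conjugacy between two elements of $\Dc_e$ preserves the Lebesgue measure, by uniqueness of the stationary measure, so it is a rotation. Hence the retraction induces a homeomorphism $\Mc_e\cong\Dc_e/\Sone$.

The circle acts freely on $\Dc_e$. Indeed, a non-trivial stabiliser is closed, so it would contain a rotation of some finite order $m\ge2$. The quotient action would then have Euler number $me>2g-2$, which is impossible. Thus $\Dc_e\to\Mc_e$ is a principal circle bundle, and the natural map $\cH^*(\Mc_e)\to\cH^*_{\Sone}(\Rep_e)$ is an isomorphism. In the previous proof we identified the latter ring with $H^*(\Mc_e^{\proj})$, by restriction. We conclude by Theorems \ref{t-Hitchin} and \ref{t-Macdonald}.
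\end{proof}

\appendix
\section{Eliminating the generators}\label{appendix}

Here we prove Proposition \ref{p-box}. We remove the generators one at a time, trading each of them for a variable in $\Pc_n$.

\subsection{Upper sets}
Let $\Hs_0\subset\Hs$ be the subgroup which fixes every point of $\frac1n\Z$.

\begin{lem}\label{l-upper}
Let $Y$ be metrisable, and let $\Omega\subset Y\times\Hs_0$ be an open set such that $(y,f)\in\Omega$ and $f'\ge f$ imply $(y,f')\in\Omega$. Then the projection of $\Omega$ onto its image in $Y$ is a homotopy equivalence.
\end{lem}

\begin{proof}
Choose a locally finite open cover $(Y_i)$ of the image, and elements $f_i\in\Hs_0$ with $Y_i\times\{f_i\}\subset\Omega$. Choose continuous functions $\chi_i$ with values in $[0,1]$, supported in $Y_i$, such that $\max_i\chi_i=1$ on the image. Let $\sigma(y)$ be the maximum of $\id$ and of the maps $(1-\chi_i(y))\id+\chi_i(y)f_i$. It dominates some $f_i$ with $y\in Y_i$, so $\sigma$ is a continuous section. The straight paths from $f$ to $\max(f,\sigma(y))$, and from there to $\sigma(y)$, stay in the fibre.
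\end{proof}

\subsection{Systems of links}
For $y,z\in\Pc_n$ and $k\in\Z$, the \emph{link} $y>_kz$ is the condition that $y_j>z_{j+k}$ for all $j$. We call $k$ its \emph{shift}, and say that the link \emph{jumps} if $y_j>z_{j+k+1}$ for some $j$. A \emph{system} is a finite list of links between sequences which depend continuously on some variables. It defines a pair of open sets $(\Omega,\Omega')$. Here $\Omega$ is the set of values of the variables for which all links hold, and $\Omega'\subset\Omega$ is the subset where at least one link jumps. For instance, $(U(p,q),U'(p,q))$ is the pair of the single link $w_x(p)>_0q$.

\begin{lem}[Elimination lemma]\label{l-elimination}
Consider a system whose variables are $s\in\Hs$ and a point $\xi$ of a metrisable space $E$. Let $u\in\Pc_n$ be a continuous function of $\xi$, and put $v=s^{-1}(u)$. Assume that one of the links has the form $s(y)>_kt$, where $y$, $t$, and all sequences appearing in the other links are continuous functions of $(\xi,v)$.

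For $d\in\Z$, let $(\Omega_d,\Omega_d')$ be the pair of the system in the variables $(\xi,v)\in E\times\Pc_n$ obtained by replacing this link with the two links
\[y>_{d-1}v\qquad\text{and}\qquad u>_{k-d}t.\]
Let $(M,M')$ be the image of $(\Omega,\Omega')$ under $(\xi,s)\mapsto(\xi,v)$. Then $(\Omega_d,\Omega_d')\subset(M,M')$, and both maps
\[(\Omega,\Omega')\longrightarrow(M,M')\longleftarrow\bigsqcup_{d\in\Z}(\Omega_d,\Omega_d')\]
are homology isomorphisms.
\end{lem}

\begin{proof}
For $z\in\Pc_n$, let $\pi_z\in\Hs$ send $j/n$ to $z_j$ for every $j$, and be affine in between. Writing $s=\pi_uf\pi_v^{-1}$ with $f\in\Hs_0$ identifies $E\times\Hs$ with $E\times\Pc_n\times\Hs_0$. In these coordinates, $\Omega$ and $\Omega'$ are stable under increasing $f$. By Lemma \ref{l-upper}, the first map is a homology isomorphism.

Let $l(j)$ be the least index with $v_{l(j)}\ge y_j$. Among the maps $s$ with $s(v)=u$, the supremum of $s(y_j)$ is $u_{l(j)}$, and it can be approached for all $j$ simultaneously. So $M$ is the set where the other links hold and $u_{l(j)}>t_{j+k}$ for all $j$. Let $M''\subset M$ be the subset where $u_{l(j)}>t_{j+k+1}$ for some $j$. Then $M'$ is the union of $M''$ and of the subset of $M$ where one of the other links jumps.

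At a point of $M\setminus M''$ we have $t_{j+k}<u_{l(j)}\le t_{j+k+1}$ for all $j$. Hence $l$ is strictly increasing. Since $l(j+n)=l(j)+n$, there is a unique $d$ such that $l(j)=j+d$ for all $j$. The point then lies in $\Omega_d$, and neither of the two new links jumps there.

Conversely, on $\Omega_d$ we have $l(j)\ge j+d$, so that $\Omega_d\subset M$. If the first new link jumps at $j$, then $l(j)\ge j+d+1$ and $u_{l(j)}>t_{j+k+1}$. If the second one jumps, the latter inequality again holds for some $j$. If neither jumps, then $l(j)=j+d$ for all $j$, and the point is not in $M''$.

We have shown that $M$ is covered by the open sets $M'$ and $\Omega_d$, that $\Omega_d\cap M'=\Omega_d'$, and that $\Omega_d\cap\Omega_{d'}\subset M'$ for $d\ne d'$. By excision, the second map is a homology isomorphism.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-box}]
Suppose that a system contains a link $[a,b](z)>_kt$, where the variables $a,b\in\Hs$ occur nowhere else, and $z$ and $t$ do not depend on them. Eliminate $a$, with $u=b^{-1}z$ and new variable $v=a^{-1}b^{-1}z$. The link is replaced by
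\[b(v)>_{d-1}v\qquad\text{and}\qquad b^{-1}z>_{k-d}t.\]
Next eliminate $b$ from the first of these, with $u=z$ and new variable $v'=b^{-1}z$. We obtain the three links
\[z>_{d-1-d'}v,\qquad v>_{d'-1}v',\qquad v'>_{k-d}t.\]
As $(d,d')$ ranges over $\Z^2$, the shifts range over all triples of integers with sum $k-2$.

Apply this to the handles $1,\dots,g$ in turn, starting from the link $w_x(p)>_0q$. We find that $(U(p,q),U'(p,q))$ has the same homology as the disjoint union of the pairs of the systems
\begin{equation}\label{e-chains}
p>_{k_0}z^1,\quad z^1>_{k_1}z^2,\quad\dots,\quad z^{2g}>_{k_{2g}}q,\qquad k_0+\dots+k_{2g}=-2g,
\end{equation}
in the variables $z^1,\dots,z^{2g}\in\Pc_n$.

If all links in \eqref{e-chains} hold, then $p_j>q_{j-2g}$ for every $j$. So in case \eqref{i-high} all these pairs are empty. If none of the $2g+1$ links jumps, then $p_j\le q_{j+1}$ for every $j$. So in case \eqref{i-low} the two members of each pair coincide. In both cases the homology vanishes.

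Finally, take $n=1$, $p_j=j$ and $q_j=j+k$, so that our pair is $(\widetilde A_k,\widetilde A_{k+1})$. The deck transformation $(a,b)\mapsto(T^ma,T^{m'}b)$ translates the variables $v$ and $v'$ of the corresponding handle by $-m-m'$ and $-m'$, and does not affect those of the other handles. All maps in Lemma \ref{l-elimination} are equivariant for the induced actions. In the end, the deck group acts on $(z^1,\dots,z^{2g})$ as the group of all integer translations. Since $n=1$, it permutes the systems \eqref{e-chains} simply transitively. Hence $H_*(A_k,A_{k+1})$ is the homology of the pair of a single one of them.

Put $j=2g-1-k$. Using the gaps in the $2g+1$ links as coordinates, this pair is
\[\Delta=\{\delta_0,\dots,\delta_{2g}>0:\ \delta_0+\dots+\delta_{2g}=j+1\},\qquad\Delta'=\bigcup_i\,\{\delta\in\Delta:\delta_i>1\}.\]
The sets in this union are convex and open, and a subfamily has non-empty intersection exactly when it has at most $j$ members. By the nerve theorem, $\Delta'$ is homotopy equivalent to the $(j-1)$-skeleton of a $2g$-simplex. So the homology of $(\Delta,\Delta')$ is concentrated in degree $j$, where it has dimension $\binom{2g}{j}$.
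\end{proof}

\end{document}
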